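\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[bookmarks]{hyperref}

\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\X{\mathcal X}
\newcommand\HH{\mathcal H}
\newcommand\J{\mathcal J}
\newcommand\DD{\mathcal D}
\newcommand\Xdiv{X^{\mathrm{div}}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ins}{\operatorname{ins}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\title{A note on products of K-semistable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

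\begin{document}

\begin{abstract}
We show that a product of polarised pairs is K-semistable if and only if its
factors are. The polarisations are arbitrary and the varieties may be singular.
More precisely, for log canonical pairs we prove that the square of Donaldson's
measure of instability is additive under products. This extends the semistable
case of Zhuang's product theorem beyond Fano varieties.
\end{abstract}

\maketitle

\section{Introduction}

A product of K\"ahler metrics of constant scalar curvature has constant scalar
curvature, so one expects K-semistability to be preserved by products. This is
far from evident from the definition, because most test configurations for
$X_1\times X_2$ do not come from the factors. For anticanonically polarised Fano
varieties it is a theorem of Zhuang \cite{Zhu}, whose proof tests stability on
one valuation at a time. For manifolds one can appeal to recent analytic
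descriptions of K-semistability (see Remark \ref{rmk:earlier}). Neither approach
covers a singular variety with a general polarisation.

The purpose of this note is to prove the statement for all normal pairs
$(X,\Delta)$ with $K_X+\Delta$ $\Q$-Cartier, and for all polarisations. It comes
from a formula which also has content for unstable varieties. Let $\ins(X)\ge0$
be the largest amount by which a test configuration of unit $L^2$ norm
destabilises $X$. We show that for log canonical pairs
$$\ins(X_1\times X_2)^2=\ins(X_1)^2+\ins(X_2)^2.$$

After recalling the definitions, we express the Mabuchi functional as the
leading order change in the average weight of a filtration when the polarisation
$L$ is moved to $L+t(K_X+\Delta)$. The minimal model program gives a version of
this which is uniform in the filtration. We then realise the change in weight as
the slope at infinity of a convex function on a finite dimensional space of
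Hermitian forms. Semistability of a factor gives a form at which this function
is nearly critical, and the tensor product of two such forms is nearly critical
for the product. We finish with examples. The strict, uniform and polystable
versions of the product theorem are not proved here.
\vspace{4mm}

{\bf Notation and Conventions: } All varieties are complex. A \emph{polarised
pair} $(X,\Delta;L)$ consists of a normal projective variety $X$ of dimension
$n\ge1$, an effective $\Q$-divisor $\Delta$ such that $K:=K_X+\Delta$ is
$\Q$-Cartier, and an ample $\Q$-line bundle $L$. Line bundles are written
additively, pullbacks are often omitted, and $L_t=L+tK$. The number $t>0$ is
rational and small enough for $L_t$ to be ample, and the integer $k$ is
sufficiently divisible. A product of polarised pairs carries the boundary
$\Delta_1\times X_2+X_1\times\Delta_2$ and the polarisation $L_1+L_2$. A basis
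is \emph{adapted} to a filtration if every step is spanned by basis vectors.

\section{Definition of the instability}

We use the language of \cite{BHJ,BJ}, where the facts recalled before Definition
\ref{def:ins} can be found. Let $\Xdiv$ be the set of valuations $c\ord_F$, where
$F$ is a prime divisor over $X$ and $c\in\Q_{\ge0}$. It contains the trivial
valuation $v_0$. Let $A\colon\Xdiv\to\Q$ be the log discrepancy of $(X,\Delta)$,
so that the pair is log canonical exactly when $A\ge0$.

Normal ample test configurations for $(X,L)$ correspond to functions on $\Xdiv$
of the form
$$\phi(v)=\max_i\big(\xi_i-v(e_i)/k\big),$$
where the $e_i$ are non-zero sections generating $kL$ and $\xi_i\in\Q$. We denote
the set of these by $\HH(L)$. Each takes its maximum at $v_0$.

By a \emph{model} we mean a smooth projective variety $\X$ with a
$\C^\times$-equivariant birational morphism to $X\times\PP^1$. Let $\tau$ be the
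coordinate on $\PP^1$ and $\X_0=\sum b_FF$ the fibre over $\tau=0$. The
restrictions $v_F$ of $b_F^{-1}\ord_F$ to $\C(X)$ form a finite set
$\Sigma(\X)\subset\Xdiv$ containing $v_0$, and every element of $\Xdiv$ appears
on some model. The log discrepancy of $F$ for
$(X\times\PP^1,\Delta\times\PP^1+X\times0)$ is $b_FA(v_F)$. Given a $\Q$-line
bundle $N$ on $X$ and a rational valued function $g$ on $\Sigma(\X)$, set
$$(N,g)=N+\sum b_F\,g(v_F)F.$$
If $\phi\in\HH(L)$ then on all sufficiently high models $(L,\phi)$ is the
pullback of the polarisation of the compactified test configuration. It is nef if
$\phi\ge0$. On such a model define
\begin{align*}
E(\phi)&=\frac{(L,\phi)^{n+1}}{(n+1)L^n},\qquad
\MA(\phi)=\frac1{L^n}\sum b_F\big((L,\phi)^n\cdot F\big)\,\delta_{v_F},\\
M(\phi)&=\frac{(K,A)\cdot(L,\phi)^n}{L^n}-n\frac{K\cdot L^{n-1}}{L^n}E(\phi).
\end{align*}
Then $\MA(\phi)$ is a probability measure, supported on the valuations given by
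the central fibre of the normal ample test configuration. For
$\phi,\psi\in\HH(L)$,
\begin{equation}\label{eq:concave}
E(\psi)\le E(\phi)+\int(\psi-\phi)\MA(\phi).
\end{equation}
The \emph{Mabuchi functional} $M$ agrees with the Donaldson--Futaki invariant
when the central fibre is reduced, and K-semistability is equivalent to $M\ge0$
on $\HH(L)$. The Duistermaat--Heckman probability measure of $\phi$ has mean
$E(\phi)$, and we write $\|\phi\|^2$ for its variance.

\begin{defn}\label{def:ins}
The \emph{instability} $\ins(X,\Delta;L)\in[0,\infty]$ is the infimum of those
$a\ge0$ such that $M(\phi)\ge-a\|\phi\|$ for all $\phi\in\HH(L)$.
\end{defn}

Thus the instability vanishes exactly for K-semistable pairs. For a manifold it
is, up to normalisation, Donaldson's lower bound for the $L^2$ distance of the
scalar curvature from its average \cite{Don}. One half of the product formula is
elementary.

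\begin{lem}\label{lem:easy}
For any polarised pairs, $\ins(X_1\times X_2)^2\ge\ins(X_1)^2+\ins(X_2)^2$.
\end{lem}
\begin{proof}
Normalised base change of degree $d$ multiplies both $M$ and the norm by $d$. So,
given test configurations $\phi_i$ for $X_i$, we may assume their central fibres
are reduced. Their fibred product is then a normal test configuration with
reduced central fibre. Its Duistermaat--Heckman measure is the convolution of
those of the factors, so the variances add. The Donaldson--Futaki invariants also
add. Without boundary this is the product formula for the CM line of Fine--Ross
\cite[Section 4]{FR}, and in general it follows by expanding the intersection
numbers on the fibred product. If $M(\phi_i)=-a_i\|\phi_i\|<0$, further base
changes make $\|\phi_1\|/\|\phi_2\|$ as close as we like to $a_1/a_2$, which
gives $\ins(X_1\times X_2)^2\ge a_1^2+a_2^2$. On a semistable factor use the
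trivial configuration.
\end{proof}

We will need filtrations attached to more general functions. Suppose that
$g\colon\Xdiv\to[0,\infty]$ has $g(v_0)<\infty$, and give $\sigma\in H^0(X,kL)$
the weight
$$w_g(\sigma)=\inf_{v\in\Xdiv}\big(v(\sigma)/k+g(v)\big).$$
For $\sigma\neq0$ this lies in $[0,g(v_0)]$. If $U\subset H^0(X,kL)$ is a
subspace, let $\bar w_g(U)$ be the average weight of a basis adapted to the
filtration $\{w_g\ge\lambda\}$ of $U$.

Choose a complete flag of smooth subvarieties on a resolution of $X$, with
valuation $\nu$, and let $\Omega$ be the Okounkov body of $L$ \cite{LM}. Let
$\Omega^\lambda\subset\Omega$ be the closed convex hull of the points
$\nu(\sigma)/k$ with $w_g(\sigma)\ge\lambda$, as $k$ varies. Put
$$T_g(\lambda)=\frac{\vol\Omega^\lambda}{\vol\Omega},\qquad
S_L(g)=\int_0^\infty T_g(\lambda)\,d\lambda.$$
By Boucksom--Chen \cite{BC}, $\dim\{w_g\ge\lambda\}/h^0(kL)$ tends to
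$T_g(\lambda)$ for almost all $\lambda$. In particular $T_g$ is independent of
the flag almost everywhere. For $\phi\ge0$ in $\HH(L)$, the function $T_\phi$ is
the tail of the Duistermaat--Heckman measure, so $S_L(\phi)=E(\phi)$.

If $\Omega'\subset\Omega$ is convex then both $k\Omega'$ and its interior contain
$k^n\vol\Omega'+O(k^{n-1})$ lattice points, with a constant depending only on
$\Omega$. As in \cite{BlJ}, this gives
\begin{equation}\label{eq:upper}
\frac{\dim\{\sigma\in H^0(X,kL):w_g(\sigma)\ge\lambda\}}{h^0(kL)}
\le T_g(\lambda)+\frac Ck
\end{equation}
with $C$ independent of $g$ and $\lambda$.

Finally, the sections of $k(L,g)$ on a model $\X$ are spanned by the
$\sigma\tau^{-j}$ with $j\ge0$ and $v(\sigma)+kg(v)\ge j$ for all
$v\in\Sigma(\X)$. Counting them gives
\begin{equation}\label{eq:volume}
\vol(L,g)=(n+1)L^n\,S_L(g).
\end{equation}
This holds if $g$ is rational on $\Sigma(\X)$ and infinite elsewhere. It also
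holds if $g\ge0$ lies in $\HH(L')$ for some polarisation $L'$ and $\X$ is
sufficiently high.

\section{The Mabuchi functional as a leading order term}

From now on $(X,\Delta)$ is log canonical. For a fixed test configuration the
expansion we want is immediate.

\begin{prop}\label{prop:fixed}
Let $\phi\in\HH(L)$ with $\phi\ge1$, and let $\X$ be a sufficiently high model.
Define $g_t$ to be $\phi+tA$ on $\Sigma(\X)$ and $\infty$ elsewhere. Then
$$S_{L_t}(g_t)=E(\phi)+tM(\phi)+o(t).$$
\end{prop}
\begin{proof}
The class $P=(L,\phi)$ is nef and big. At such a class the volume is
differentiable, with derivative $(n+1)P^n$ \cite{BFJ}. Apply this in the
direction $(K,A)$ and use \eqref{eq:volume}.
\end{proof}

The error here depends on $\phi$. To obtain a uniform lower bound we allow the
test configuration on the right to change. Fix an integer $\gamma>0$ such that
$\gamma L-K$ is ample.

\begin{lem}\label{lem:mmp}
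For $\psi\in\HH(L)$ there is a $\phi\in\HH(L)$ such that
$$\psi\le(1+\gamma t)\phi\le\psi+tA,$$
with equality on the right at each point of the support of $\MA(\phi)$.
\end{lem}
\begin{proof}
We use the following theorem of Hacon--Xu \cite[Theorem 1.1]{HX}. A dlt pair with
rational boundary, projective over a normal variety, has a good minimal model if
it has one over an open subset of the base which meets the image of every log
canonical centre.

Work over $\C\subset\PP^1$. Take a model $\X$ which is sufficiently high for
$\psi$ and is a log resolution of $(X\times\C,\Delta\times\C+X\times0)$. Let
$\Gamma$ be the strict transform of this boundary plus the reduced exceptional
divisor. Then $K_\X+\Gamma\sim_\Q(K,A)+F'$, where $F'$ is effective and its
components are exceptional and dominate $\C$. The class
$(t^{-1}L+\gamma L-K,\,t^{-1}\psi)$ is semiample. Let $D$ be a general
$\Q$-divisor in it with small coefficients. For small rational $\epsilon>0$ the
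pair $(\X,\Gamma-\epsilon\X_0+D)$ is dlt, none of its log canonical centres lies
in $\X_0$, and
$$K_\X+\Gamma-\epsilon\X_0+D\sim_\Q t^{-1}\mathcal N+F',\qquad
\mathcal N=\big((1+\gamma t)L,\ \psi+tA\big).$$
Over $\C^\times$ this is the pullback of a relatively ample class on
$X\times\C^\times$ plus an effective exceptional divisor. So there the pair has a
good minimal model, namely a dlt modification of its image on $X\times\C^\times$.
Hence it has one over $\C$. Adding $F'$ does not change the spaces of sections,
so $R=\bigoplus_kH^0(\X,k\mathcal N)$ is finitely generated.

Pass to a Veronese subring generated in a single degree $k$, by elements
$e_i\tau^{-k\xi_i}$, and define $\phi\in\HH(L)$ by
$$(1+\gamma t)\phi(v)=\max_i\big(\xi_i-v(e_i)/k\big).$$
As $(\X,\Gamma)$ is log canonical, $R$ is unchanged on passing to a higher model.
This gives $(1+\gamma t)\phi\le\psi+tA$ on all of $\Xdiv$. The function $\psi$
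also belongs to $\HH((1+\gamma t)L)$, and since $A\ge0$ the sections defining it
give elements of $R$. Thus $\psi\le(1+\gamma t)\phi$.

The normal ample test configuration of $\phi$ is the log canonical model
$\operatorname{Proj}R$. The map from $\X$ to it extracts no divisors, and a
divisor which it does not contract is not in the fixed part of $k\mathcal N$.
This is the equality claimed.
\end{proof}

\begin{prop}\label{prop:uniform}
There is a constant $C$, depending only on $(X,\Delta;L)$, with the following
property. For small $t$ and any $\psi\in\HH(L)$ with $0\le\psi\le1$, there is a
$\phi\in\HH(L)$ with $0\le\phi\le1$ and $\phi\ge\psi-Ct$ such that
\begin{align}
S_{L_t}(\psi+tA)&\ge E(\psi)+tM(\phi)-Ct^2,\label{eq:first}\\
S_{L_t}(\psi+tA)&\ge E(\phi)-Ct.\label{eq:second}
\end{align}
\end{prop}
\begin{proof}
Take $\phi$ from Lemma \ref{lem:mmp}. The lower bounds on $\phi$ are clear, and
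$\phi\le\phi(v_0)\le\psi(v_0)\le1$. The classes $P=(L,\phi)$ and
$Q=(\gamma L-K,0)$ are nef, as is $(L,1)$, and $(L,1)-P$ is effective. So the
numbers $P^iQ^{n+1-i}$ are bounded independently of $\psi$ and $t$. Now
$(L_t,(1+\gamma t)\phi)=(1+\gamma t)P-tQ$. By \eqref{eq:volume} and Siu's
inequality for the volume of a difference of nef classes
\cite[Theorem 2.2.15]{Laz},
\begin{align*}
(n+1)L_t^n\,S_{L_t}(\psi+tA)&\ge\vol\big((1+\gamma t)P-tQ\big)\\
&\ge(1+\gamma t)^{n+1}P^{n+1}-(n+1)t(1+\gamma t)^nP^nQ\\
&=P^{n+1}+(n+1)t\,P^n(\gamma P-Q)+O(t^2).
\end{align*}
All coefficients are uniformly bounded, which gives \eqref{eq:second}. Since
$\gamma P-Q=(K,\gamma\phi)$, dividing by $(n+1)L_t^n$ yields
$$S_{L_t}(\psi+tA)\ge E(\phi)+tM(\phi)-t\int(A-\gamma\phi)\MA(\phi)-Ct^2.$$
On the support of $\MA(\phi)$ we have $t(A-\gamma\phi)=\phi-\psi$, so
\eqref{eq:first} follows from \eqref{eq:concave}.
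\end{proof}

\begin{rmk}
Improving a test configuration by the minimal model program is an idea of Li--Xu
\cite{LX}. Approximating the entropy by adding $tA$ and taking an envelope
underlies the $\mathrm K^\beta$-stability of Darvas--Zhang \cite{DZ}. For
manifolds, Proposition \ref{prop:uniform} is close to the approximation results
of Trusiani \cite{Tru} and Papazachariou \cite{Pap}.
\end{rmk}

Next we show that $S_{L_t}(\psi+tA)$ is nearly attained at a finite level which
is independent of $\psi$. Let
$$U=U_{k,t}\subset H^0(X,kL_t)$$
be the space of sections vanishing on the non-klt locus of $(X,\Delta)$. Its
codimension is $O(k^{n-1})$.

\begin{prop}\label{prop:level}
For fixed $t$ there is a constant $C_t$ such that for all large $k$ and all
$\psi\in\HH(L)$ with $0\le\psi\le1$,
$$\bar w_{\psi+tA}(U)\ge S_{L_t}(\psi+tA)-C_t/k.$$
\end{prop}
\begin{proof}
We begin with a lifting statement. Let $W=W_0\supset\dots\supset W_n$ be a flag of
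smooth irreducible projective varieties with $\dim W_i=n-i$, and let $Y$ be an
ample divisor on $W$ such that each $Y|_{W_{i-1}}-W_i$ is nef. Suppose that $N$ is
a line bundle, $D$ is an effective $\Q$-divisor, $N-D-nY$ is ample, and
$\alpha=\nu(D)$ is integral. We claim that $(K_W+N)\otimes\J(D)$ has a section
with valuation $\alpha$, where $\J$ denotes the multiplier ideal.

This is trivial for $n=0$. Otherwise write $D=\alpha_1W_1+D_1$ and
$N_1=N-(\alpha_1+1)W_1$. By induction $(K_{W_1}+N_1)\otimes\J(D_1|_{W_1})$ has a
section with valuation $(\alpha_2,\dots,\alpha_n)$. There is an exact sequence
$$0\to\J(D_1)(-W_1)\to\operatorname{adj}\to\J(D_1|_{W_1})\to0$$
in which the adjoint ideal $\operatorname{adj}$ is contained in $\J(D_1)$
\cite[Section 9.5]{Laz}. Since $N_1-D_1$ is ample, Nadel vanishing lifts our
section to $(K_W+N-\alpha_1W_1)\otimes\J(D_1)$. Multiplying by the equation of
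$\alpha_1W_1$ proves the claim.

Now let $W\to X$ be a log resolution and write $K_W+\Delta_W=K$. Choose an
effective exceptional integral divisor $G$ with $\Delta_W+G\ge0$, and a very
ample divisor $Y$. Fix an integer $c\ge1/t$ such that $cL_t-K-nY$ is big, and so
is the sum of an ample class and an effective $\Q$-divisor $F$. Take a flag cut
out by general members of $|Y|$, ending in a point outside the supports of
$\Delta_W$, $G$ and $F$. Let $\Omega^\lambda$ be the bodies associated to $L_t$
and $g=\psi+tA$.

Suppose that $0\le\lambda\le1$ and $\alpha$ is a lattice point in the interior of
$(k-c)\Omega^\lambda$. Taking a rational convex combination of divisors of
sections, we find an effective $D\sim_\Q(k-c)L_t$ with $\nu(D)=\alpha$ and
$$v(D)\ge(k-c)(\lambda-g(v))\quad\text{for all }v\in\Xdiv.$$
Apply the claim to $N=kL_t+G-K_W$ and the divisor $D+\Delta_W+G+F$. As $G$ is
exceptional we obtain $\sigma\in H^0(X,kL_t)$ with $\nu(\sigma)=\alpha$ and
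$v(\sigma)+A(v)>v(D)$ for all $v\ne v_0$. In particular $\sigma\in U$. Since
$cg\ge A$, we also have $v(\sigma)+kg(v)\ge(k-c)\lambda$ for all $v$. Sections
with different valuations are independent, so
$$\dim\{\sigma\in U:w_g(\sigma)\ge(1-c/k)\lambda\}
\ge k^n\vol\Omega^\lambda-O(k^{n-1})$$
uniformly in $\psi$ and $\lambda$. Integrating over $[0,1]$ finishes the proof.
\end{proof}

\section{Positivity of a determinant}

Fix $t$ and a large $k$ such that $m=kt\ge2$ is an integer, $mK$ is Cartier and
$kL$ is very ample. Put $V=H^0(X,kL)$ and let $U\subset H^0(X,kL+mK)$ be as above.

Hermitian forms are always positive definite. For a form $H$ on $V$ we write
$B_H=\sum|e_i|^2$, where $e_i$ is an orthonormal basis, and similarly for forms on
$U$. An $H$-self-adjoint operator $\xi$ determines the ray
$H_s=H(e^{-s\xi}\cdot,\cdot)$. If the $e_i$ are eigenvectors with eigenvalues
$\xi_i$ then $B_{H_s}=\sum e^{s\xi_i}|e_i|^2$, and we set
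$$\psi_\xi(v)=\max_i\big(\xi_i-v(e_i)/k\big).$$
The trace is normalised so that $\tr1=1$, and $\|\cdot\|_p$ denotes the
corresponding Schatten norm. Put $\bar\xi=\tr\xi$. The formulae
$$d_\infty(H,H_1)=\|\xi\|_\infty,\qquad d_2(H,H_1)=\|\xi-\bar\xi\|_2$$
define a complete metric and a pseudometric on the space of forms. The second is
the symmetric space distance between forms up to scale.

Given forms $H$ on $V$ and $G$ on $U$, define a new form on $U$ by
$$\Psi(G,H)(\sigma,\sigma)=\int_X|\sigma|^2B_G^{-1+1/m}B_H^{-1/m}.$$
The integrand is intrinsically a volume form on the smooth locus, with poles
along $\Delta$. For $\sigma\in U$ it is at most a multiple of
$|\sigma|^{2/m}B_H^{-1/m}$, which is integrable because the pair is log canonical
and $\sigma$ vanishes on the non-klt locus. For any other section of $kL_t$ the
integral diverges. Differentiating under the integral shows that $\Psi$ is smooth.

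The map $\Psi(\cdot,H)$ is monotone and homogeneous of degree $1-1/m$, so it
contracts $d_\infty$ by this factor. It therefore has a unique fixed point
$\Theta=\Theta(H)$, which is smooth in $H$ by the implicit function theorem.
Uniqueness gives $\Theta(cH)=c\Theta(H)$ for $c>0$.

\begin{defn}
With determinants taken in fixed bases, let
$$\DD(H)=\frac{\log\det H}{\dim V}-\frac{\log\det\Theta(H)}{\dim U}.$$
\end{defn}

This function is unchanged by scaling $H$. The fixed point equation says that
$$\mu_H=\frac1{\dim U}B_\Theta^{1/m}B_H^{-1/m}$$
satisfies
\begin{equation}\label{eq:balanced}
\int_X\frac{\sigma_i\bar\sigma_j}{B_\Theta}\,\mu_H=\frac{\delta_{ij}}{\dim U}
\end{equation}
for a $\Theta$-orthonormal basis $\sigma_i$. In particular $\mu_H$ is a
probability measure.

\begin{lem}\label{lem:gradient}
Define a self-adjoint operator $\rho_H$ on $V$ by
$$\tr(\rho_H\xi)=\int_X\frac{\sum\xi_i|e_i|^2}{B_H}\,\mu_H.$$
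The derivative of $\DD(H_s)$ at $s=0$ is $\tr((\rho_H-1)\xi)$. On a product of
log canonical pairs, with the same $k$ and $t$ for both factors,
$$\rho_{H^{(1)}\otimes H^{(2)}}=\rho_{H^{(1)}}\otimes\rho_{H^{(2)}}.$$
\end{lem}
\begin{proof}
Let a prime denote the derivative at $s=0$. By \eqref{eq:balanced},
$$-\frac{(\log\det\Theta)'}{\dim U}=\int(\log B_\Theta)'\mu_H.$$
As $\mu_H$ has constant mass, this equals
$\int(\log B_H)'\mu_H=\tr(\rho_H\xi)$.

For a product, the non-klt locus is the union of the preimages of those of the
factors. So $V=V_1\otimes V_2$ and $U=U_1\otimes U_2$. By Fubini's theorem the
tensor product of the two fixed points is a fixed point. Hence $\mu_H$ is the
product of the two measures, and the formula for $\rho$ follows.
\end{proof}

\begin{prop}\label{prop:convex}
The function $\DD(H_s)$ is convex in $s$.
\end{prop}
\begin{proof}
We use positivity of direct images, due to Berndtsson--P\u aun \cite{BP}, in the
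form given in \cite[Theorem 21.1]{HPS}. Let $N$ be a line bundle on a projective
manifold $W$. Suppose its pullback to $W\times\C$ has a semipositively curved
singular metric whose restrictions to the fibres are locally uniformly
comparable. Then the $L^2$ metric on the trivial bundle of square integrable
sections of $K_W+N$ is Griffiths semipositive.

Let $W$ be a log resolution of the pair, with $K_W+\Delta_W=K$. Choose an effective
exceptional integral divisor $F$ with $\Delta_W+F\ge0$, and put
$$N=kL_t+F-K_W\sim_\Q(1-\tfrac1m)kL_t+\tfrac1mkL+(\Delta_W+F).$$
Then $H^0(W,K_W+N)=H^0(X,kL_t)$. Let $G_0$ be a constant form on $U$ and define
$G_{j+1}(s)=\Psi(G_j(s),H_s)$, where $s$ is the real part of a coordinate on $\C$.
The weight $\log B_{H_s}$ is plurisubharmonic on $W\times\C$. If $G_j$ is Griffiths
semipositive then so is the weight $\log B_{G_j}$, as $B_{G_j}$ is the squared dual
norm of the evaluation functional. These weights and the divisor $\Delta_W+F$
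define a semipositive metric on $N$. Its space of square integrable sections is
$U$, and the $L^2$ metric is $G_{j+1}$.

By induction every $G_j$ is Griffiths semipositive, so $-\log\det G_j(s)$ is
convex. Now $G_j(s)\to\Theta(H_s)$, and $\log\det H_s$ is affine.
\end{proof}

We may therefore define the slope $\DD^\infty(\xi)=\lim_{s\to\infty}\DD(H_s)/s$.
It is positively homogeneous, and unchanged by adding a scalar to $\xi$. As
$\|\rho_H\|_1=1$, the function $\DD$ is Lipschitz for $d_\infty$. So for a fixed
eigenbasis the slope is continuous in the eigenvalues.

\begin{prop}\label{prop:slope}
Suppose that $\xi\ge0$.
\begin{enumerate}
\item $\DD^\infty(\xi)\ge\bar w_{\psi_\xi+tA}(U)-\bar\xi$.
\item Let $\X$ be a model. If $g$ is finite and at least $\psi_\xi+tA$ on
$\Sigma(\X)$, and is infinite elsewhere, then
$\DD^\infty(\xi)\le\bar w_g(U)-\bar\xi$.
\end{enumerate}
\end{prop}
\begin{proof}
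For $\sigma\in U$ put $I_s(\sigma)=\int_X|\sigma|^{2/m}B_{H_s}^{-1/m}$. If $\sigma$
has unit norm for $\Theta=\Theta(H_s)$ then $f=|\sigma|^2/B_\Theta$ satisfies
$f\le1$ and $\int f\mu_{H_s}=1/\dim U$, while
$I_s(\sigma)=\dim U\int f^{1/m}\mu_{H_s}$. Thus $1\le I_s(\sigma)\le\dim U$. By
homogeneity, for all $\sigma$ and $s$,
\begin{equation}\label{eq:compare}
(\dim U)^{-m}I_s(\sigma)^m\le\Theta(H_s)(\sigma,\sigma)\le I_s(\sigma)^m.
\end{equation}

(1) Fix a non-zero $\sigma\in U$ and let $w=w_{\psi_\xi+tA}(\sigma)$. Take a log
resolution of the pair and of the divisors of $\sigma$ and the $e_i$. Cover it by
finitely many polydiscs in which these divisors are supported on coordinate
hyperplanes. In one of them write $|z_a|^2=e^{-r_a}$, and let $v_r$ be the
monomial valuation with weights $r\in\mathbb R^n_{\ge0}$. The contribution of the
polydisc to $I_s(\sigma)$ is at most a constant times $\int e^{-h(r)}dr$, where
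$$h(r)=\frac1m\Big(v_r(\sigma)+\max_i\big(s\xi_i-v_r(e_i)\big)\Big)+A(v_r).$$
Applying the definition of $w$ to $kv_r/s$, and using continuity in $r$, gives
$h(r)\ge sw/m$. The maximum is non-negative because the $e_i$ have no common zero.
So we also have $h(r)\ge v_r(\sigma)/m+A(v_r)\ge c|r|$ for some $c>0$, because
$\sigma\in U$. Thus for each $\eta\in(0,1)$,
$$I_s(\sigma)^m\le C_\eta e^{-(1-\eta)sw}.$$
Apply this to an adapted basis of $U$, use \eqref{eq:compare} and Hadamard's
inequality, and let $\eta\to0$.

(2) Let $\sigma_i$ be a basis of $U$ adapted to $w_g$, with weights $w_i$. Take
$\tau=e^{-s/2k}$ and consider
$$\sigma=\sum a_i\tau^{-kw_i}\sigma_i,\qquad\sum|a_i|^2=1.$$
We claim that $I_s(\sigma)\ge c>0$ uniformly in $a$ for large $s$. By
\eqref{eq:compare} this gives $\det\Theta(H_s)\ge c'e^{-s\sum w_i}$, which is what
we want.

Near a general point of a component $F$ of $\X_0$ choose coordinates $(u,z)$ with
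$\tau=u^{b_F}$, and trivialise $kL$ and $mK$ using local generators on $X$. Write
$v=v_F$. On the slice $u=\tau^{1/b_F}$ we have $B_{H_s}\le C\tau^{-2k\psi_\xi(v)}$.
The volume form given by the generator of $mK$ is comparable to $\tau^{2A(v)}$
times Lebesgue measure in $z$. Hence
$$I_s(\sigma)\ge c\int\big|\tau^{kg(v)}\sigma(\tau^{1/b_F},z)\big|^{2/m},$$
the integral being over a fixed small polydisc. As $\tau\to0$, the function inside
the modulus converges uniformly to $\sum a_if_{i,F}(z)$. Here $f_{i,F}$ is the
restriction of $\tau^{-v(\sigma_i)}\sigma_i$ to $F$ if $v(\sigma_i)/k+g(v)=w_i$,
and is zero otherwise. By compactness of the unit sphere, it suffices to show
that these limits cannot vanish for all $F$ at once.

Suppose they do. The generator of the $\C^\times$-action is tangent to $F$, and
$f_{i,F}$ is an eigenfunction for it with eigenvalue $k(g(v)-w_i)$. So for every
$\lambda$ and every $F$ we have $\sum_{w_i=\lambda}a_if_{i,F}=0$. This says that
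$\sum_{w_i=\lambda}a_i\sigma_i$ has weight greater than $\lambda$. As the basis is
adapted, all the $a_i$ vanish, a contradiction.
\end{proof}

\begin{rmk}
The form $\Theta(H)$ is the Lewis ellipsoid \cite{Lew} of $U$, regarded as a
subspace of $L^{2/m}$. Its construction by a contraction is that of Cohen--Peng
\cite{CP}. We use it because it is both comparable to the $L^{2/m}$ pseudonorm
and exactly multiplicative under products.
\end{rmk}

\section{Semistability of products}

We now turn a bound on the instability into a nearly critical point of $\DD$.

\begin{prop}\label{prop:critical}
Suppose that $(X,\Delta)$ is log canonical and $a=\ins(X,\Delta;L)$ is finite.
There is a constant $C$ such that for all small $t$, and all $k$ sufficiently large
depending on $t$, there is a form $H$ on $V$ with
$$\rho_H=1+\alpha+\beta,\qquad\tr\alpha=0,\quad\|\alpha\|_2\le ta,\quad
\|\beta\|_1\le Ct^{3/2},$$
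where $\alpha$ and $\beta$ are self-adjoint.
\end{prop}
\begin{proof}
Below, $C$ denotes various constants depending only on $(X,\Delta;L)$. Fix a form
$H^0$. We first show that every ray from it satisfies
\begin{equation}\label{eq:slopebound}
\DD^\infty(\xi)\ge-ta\|\xi-\bar\xi\|_2-\epsilon\|\xi\|_\infty,
\qquad\epsilon=Ct^{3/2}.
\end{equation}
By translation, scaling and continuity, it is enough to prove this without the
factor $\|\xi\|_\infty$ when the eigenvalues are rational and lie in $[0,1]$. Then
$\psi=\psi_\xi$ belongs to $\HH(L)$ and $0\le\psi\le1$.

Let $T_\xi(\lambda)$ be the proportion of eigenvalues which are at least $\lambda$.
Since $w_\psi(e_i)\ge\xi_i$, inequality \eqref{eq:upper} gives
$T_\xi\le T_\psi+t^2$ for large $k$, and so $\bar\xi\le E(\psi)+t^2$. Take $\phi$
from Proposition \ref{prop:uniform}. Combining that result with Propositions
\ref{prop:level} and \ref{prop:slope}(1), we obtain
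$$\DD^\infty(\xi)\ge tM(\phi)-Ct^2\qquad\text{and}\qquad
\DD^\infty(\xi)\ge E(\phi)-\bar\xi-Ct.$$
The required size of $k$ is independent of $\xi$.

There is nothing to prove if $\DD^\infty(\xi)\ge0$. Otherwise the second
inequality gives $\int_0^1(T_\phi-T_\xi)\le Ct$. On the other hand
$\phi\ge\psi-Ct$ implies $T_\xi(\lambda)\le T_\phi(\lambda-Ct)+t^2$, so the
positive part of $T_\xi-T_\phi$ has integral at most $Ct$. Hence
$\int_0^1|T_\phi-T_\xi|\le Ct$. The two distributions are supported in $[0,1]$, so
their variances differ by at most $Ct$. Therefore
$$M(\phi)\ge-a\|\phi\|\ge-a\|\xi-\bar\xi\|_2-Ct^{1/2},$$
and \eqref{eq:slopebound} follows from the first inequality.

Now consider the continuous function
$$H\mapsto\DD(H)+ta\,d_2(H^0,H)+2\epsilon\,d_\infty(H^0,H).$$
On each ray from $H^0$ with $\|\xi\|_\infty=1$ it is convex, with limiting slope at
least $\epsilon$. So some difference quotient from $s=0$ exceeds $\epsilon/2$. This
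persists for nearby $\xi$ by continuity, and for all later times by convexity. By
compactness of the unit sphere the function tends to infinity, and so attains its
minimum at some $H$. The triangle inequalities and Lemma \ref{lem:gradient} give
$$|\tr((\rho_H-1)\xi)|\le ta\|\xi-\bar\xi\|_2+2\epsilon\|\xi\|_\infty$$
for all $H$-self-adjoint $\xi$. By the Hahn--Banach theorem, a linear functional
bounded by a sum of two seminorms is a sum of two functionals, one bounded by each.
These are represented by the required $\alpha$ and $\beta$.
\end{proof}

\begin{thm}\label{thm:main}
If $(X_1,\Delta_1;L_1)$ and $(X_2,\Delta_2;L_2)$ are log canonical polarised pairs
then
$$\ins(X_1\times X_2)^2=\ins(X_1)^2+\ins(X_2)^2.$$
\end{thm}
\begin{proof}
Write $(X,\Delta;L)$ for the product, which is log canonical. Put $a_i=\ins(X_i)$
and $a^2=a_1^2+a_2^2$. By Lemma \ref{lem:easy} we may assume that $a$ is finite,
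and must show that $M(\phi)\ge-a\|\phi\|$ for $\phi\in\HH(L)$. Adding a constant,
we may assume $\phi\ge1$.

Fix a small $t$. For large $k$ let $H^{(1)}$ and $H^{(2)}$ be the forms given by
Proposition \ref{prop:critical} on the factors, with operators
$\rho_i=1+\alpha_i+\beta_i$, and put $H=H^{(1)}\otimes H^{(2)}$. By Lemma
\ref{lem:gradient}, $\rho_H=1+\alpha+\beta$ where
\begin{align*}
\alpha&=\alpha_1\otimes1+1\otimes\alpha_2,\\
\beta&=\beta_1\otimes1+1\otimes\beta_2+(\rho_1-1)\otimes(\rho_2-1).
\end{align*}
The summands of $\alpha$ are traceless and orthogonal, so $\|\alpha\|_2\le ta$.
Since $\|\rho_i-1\|_1\le Ct$, we have $\|\beta\|_1\le Ct^{3/2}$.

Choose an $H$-orthonormal basis $e_i$ of $H^0(X,kL)$ adapted to $w_\phi$, and let
$\xi$ act on $e_i$ by $w_\phi(e_i)$. Then $\psi_\xi\le\phi$ and
$0\le\xi\le\phi(v_0)$. Let $g_t$ be as in Proposition \ref{prop:fixed}. By
Proposition \ref{prop:convex} the initial derivative of $\DD(H_s)$ is at most its
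slope at infinity, so Proposition \ref{prop:slope}(2) gives
$$-ta\|\xi-\bar\xi\|_2-Ct^{3/2}\phi(v_0)\le\DD^\infty(\xi)
\le\bar w_{g_t}(U)-\bar\xi.$$
The outer terms do not depend on $H$. As $k\to\infty$, the distribution of the
eigenvalues of $\xi$ converges to the Duistermaat--Heckman measure of $\phi$. Also
$\bar w_{g_t}(U)\to S_{L_t}(g_t)$, because $U$ has codimension $O(k^{n-1})$. Thus
$$S_{L_t}(g_t)-E(\phi)\ge-ta\|\phi\|-Ct^{3/2}\phi(v_0).$$
Divide by $t$, let $t\to0$ and apply Proposition \ref{prop:fixed}.
\end{proof}

\begin{cor}\label{cor:main}
A product of polarised pairs is K-semistable if and only if each factor is
K-semistable.
\end{cor}
\begin{proof}
If the product is K-semistable then so are the factors, by Lemma \ref{lem:easy}.
Conversely, a K-semistable pair is log canonical by a theorem of Odaka \cite{Oda}
(see \cite[Section 9]{BHJ} for pairs), so Theorem \ref{thm:main} applies.
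\end{proof}

\begin{rmk}\label{rmk:earlier}\
\begin{enumerate}
\item Zhuang \cite{Zhu} proves Corollary \ref{cor:main} for anticanonically
polarised Fano varieties, where he also treats the stronger notions of
K-stability.
\item For manifolds without boundary, the work of Boucksom--Jonsson \cite{BJ2},
Darvas--Zhang \cite{DZ} and Trusiani \cite{Tru} relates algebraic stability to the
K-energy, and Tian--Zhang \cite{TZ} study K-semistable manifolds through metrics of
almost constant scalar curvature. As scalar curvature is additive, this gives an
analytic route to the product theorem in that case, for which we make no claim of
priority. The proof above does not use the scalar curvature equation, and this is
what allows singularities and boundaries.
\item Tensoring points with small moment map is a familiar use of Kempf--Ness
theory (see for instance \cite{CVZ}). The passage from slopes at infinity to small
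gradients for convex functions on symmetric spaces is studied in \cite{KLM}.
\end{enumerate}
\end{rmk}

\section{Examples}

\begin{example}
Let $X_1$ be a K-semistable log Fano pair with its anticanonical polarisation. Let
$X_2$ be a log canonical pair with $K\equiv0$ and any polarisation, and $X_3$ a log
canonical pair polarised by $K$. The last two are K-semistable
\cite[Section 9]{BHJ}. So $X_1\times X_2\times X_3$ is K-semistable for the
polarisation $c_1L_1+c_2L_2+c_3L_3$, for all positive rational $c_i$. In the same
way, a product of two K-semistable log Fano pairs remains K-semistable when the
anticanonical polarisations of the factors are given different weights.
\end{example}

\begin{example}
The map $\phi\mapsto c\phi$ from $\HH(L)$ to $\HH(cL)$ preserves $M$ and multiplies
the norm by $c$. So for log canonical pairs
$$\ins(X_1\times X_2;c_1L_1+c_2L_2)^2
=\frac{\ins(X_1;L_1)^2}{c_1^2}+\frac{\ins(X_2;L_2)^2}{c_2^2}.$$
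In particular, if $X_2$ is K-semistable then the instability of the product is
already computed by test configurations pulled back from $X_1$. For the $r$-fold
product of a pair with itself we get $\ins(X^r)=\sqrt r\,\ins(X)$.
\end{example}

\begin{rmk}
The argument does not identify the test configurations of a K-semistable product
on which $M$ vanishes, since the convexity in Proposition \ref{prop:convex} is used
without a remainder. A quantitative version, uniform in $k$ and $t$, appears to be
what is needed to treat K-stability and uniform K-stability by this method.
\end{rmk}

\end{document}
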